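\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}

\DeclareMathOperator{\overlap}{overlap}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\glue}{glue}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\sloppy
\title{Shortest Common Superstring Below the $2^n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Golovnev, Kulikov, Logunov, Mihajlin, and Nikolaev asked whether the hierarchical graph can be used to find a shortest common superstring of $n$ strings of arbitrary length in time $(2-\varepsilon)^n$. We answer this question affirmatively. We give a randomized algorithm running in time $1.97^n\poly(N)$ and a deterministic one running in time $1.9999^n\poly(N)$, where $N$ is the input length.

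Both algorithms rest on a dichotomy. A fractional greedy algorithm predicts, level by level, which ends of the strings an optimal solution has already used. If the prediction is accurate, dynamic programming over the levels has few states. If it is inaccurate, then the pairs chosen by the greedy algorithm meet unusually often in the optimal solution. Such meetings form an outerplanar graph, and this lets us discard all but an exponentially small fraction of the Bellman--Held--Karp table.

Recently announced subexponential algorithms for Hamiltonicity, if they extend to weighted instances, give asymptotically better bounds. Our proofs are independent of them.
\end{abstract}

\section{Introduction}

In the \emph{shortest common superstring problem} (SCS), the input is a set of $n$ strings of total length $N$, and the goal is a string of minimum length in which all of them occur. The problem is $\mathbf{NP}$-hard~\cite{GMS80} and $\mathbf{MAX}$-$\mathbf{SNP}$-hard~\cite{BJLTY94}.

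Golovnev et al.~\cite{GKLMN19} studied SCS through its \emph{hierarchical graph}, mainly in search of a $2$-approximation. That question has moved quickly in 2026. The approximation ratio of the classical greedy algorithm is now known to lie between $2.4$ and $3$~\cite{CGH26}, and a $2$-approximation by a different algorithm has been announced~\cite{OAI26}.

This paper concerns exact algorithms, the other algorithmic question raised in~\cite{GKLMN19}. SCS is a special case of the asymmetric Traveling Salesman Problem (TSP), so it can be solved in time $2^n\poly(N)$~\cite{Bel62,HK62}. For strings of length at most $r$, the hierarchical graph gives time $(2-\varepsilon_r)^n$~\cite{GKM14}, but $\varepsilon_r$ tends to zero as $r$ grows. The authors of~\cite{GKLMN19} ask whether the hierarchical graph yields a constant $\varepsilon>0$ for strings of all lengths.

There has been very recent progress on general graphs. Koana and Kumabe~\cite{KK26} gave a randomized $O(1.9133^n)$-time algorithm for unweighted directed Hamiltonicity. Two preprints of December 2026~\cite{KKN26,After26} announce subexponential algorithms for Hamiltonicity, and~\cite{KKN26} remarks that its sparsification step also applies to TSP. If these methods carry over to polynomially bounded weights, which seems likely, they solve SCS in time $2^{o(n)}\poly(N)$. In that case our result falls short of the best asymptotic bound, and we do not claim such a record. What we provide is a direct answer to the question of~\cite{GKLMN19}, with explicit constants, obtained from the structure of optimal superstrings.

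\subsection{Our contributions}

\begin{theorem}\label{thm:main}
A shortest common superstring of $n$ strings of total length $N$ can be found
\begin{enumerate}
\item[(a)] in time $1.97^n\poly(N)$ by a randomized algorithm that succeeds with probability at least $2/3$;
\item[(b)] in time $1.9999^n\poly(N)$ by a deterministic algorithm.
\end{enumerate}
\end{theorem}

There is no restriction on the lengths of the strings or on the alphabet. The proof has three parts.

\subsubsection{Normalized solutions are outerplanar}
In the hierarchical graph, a solution descends from each input string and then ascends to the next one. The descent from $s$ may meet the ascent to $t$ even though $t$ does not follow $s$. We show that in a suitably normalized optimal solution no two such meetings interleave (Section~\ref{sec:normal}). This is a counterpart of the collapsing procedure of~\cite{GKLMN19}. Its proof is an exchange argument based on the Monge inequality, a standard tool for superstrings~\cite{BJLTY94}.

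\subsubsection{A fractional greedy algorithm}
We scan the overlaps from longest to shortest and assign fractional weights to them (Section~\ref{sec:greedy}). The running totals predict which ends of the strings a solution has used so far. The key inequality says that the squared error of this prediction is paid for by weight placed on actual meetings. The update is the familiar primal-dual step for vertex cover. Its analysis follows the distance argument for the relaxation method of Agmon and of Motzkin and Schoenberg~\cite{Agm54,MS54}.

\subsubsection{Two dynamic programs}
If the error is large at some moment, the optimal solution can be assembled through sets of strings that are noticeably biased with respect to the greedy weights. Such sets are exponentially rare (Section~\ref{sec:far}). Trimming the Bellman--Held--Karp table in this way is in the spirit of the algorithm for bounded-degree graphs~\cite{BHKK12}, although our overlap graph may be dense.

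If the error is always small, we sweep through the overlaps and keep only the states close to the prediction (Section~\ref{sec:near}). Here we record connectivity using the matchings connectivity basis of Cygan, Kratsch, and Nederlof~\cite{CKN18} and the rank-based method of Bodlaender et al.~\cite{BCKN15}.

\section{Definitions}

\subsection{Shortest Common Superstring Problem}
Let $\overlap(s,t)$ be the longest suffix of $s$ that is a prefix of $t$. As usual, we delete input strings that occur inside other input strings. We then add one string consisting of a single fresh symbol. Let $\mathcal S$ be the resulting set and, from now on, let $n=|\mathcal S|$. We may assume that $n\ge4$.

Each string has two \emph{ends}, a \emph{head} and a \emph{tail}. Let $V$ be the set of all $2n$ ends. For distinct $s,t\in\mathcal S$, the \emph{pair} $(s,t)$ consists of the tail of $s$ and the head of $t$. Its \emph{weight} is $w(s,t)=|\overlap(s,t)|$.

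A \emph{tour} is the set of $n$ pairs of consecutive strings in a cyclic order of $\mathcal S$. Cutting a maximum-weight tour at the fresh symbol and merging consecutive strings gives a shortest superstring. So it suffices to find a tour of maximum weight.

Fix an ordering $e_1,\dots,e_m$ of all $m=n(n-1)$ pairs by non-increasing weight. We use only one property of overlaps.

\begin{lemma}[Monge inequality]\label{lem:monge}
Let $(s,t)$, $(s,t')$, $(s',t)$, $(s',t')$ be four distinct pairs. If $(s,t)$ precedes both $(s,t')$ and $(s',t)$, then
\[w(s,t)+w(s',t')\ge w(s,t')+w(s',t)\,.\]
\end{lemma}
\begin{proof}
Let $v=\overlap(s,t)$. Then $\overlap(s,t')$ is a suffix of $v$ and $\overlap(s',t)$ is a prefix of $v$. If their lengths add up to more than $|v|$, their common part in $v$ is a suffix of $s'$ and a prefix of $t'$. Its length is $w(s,t')+w(s',t)-|v|$.
\end{proof}

\subsection{Hierarchical Graph and Active Pairs}
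The vertices of the hierarchical graph are the substrings of the input strings. Its arcs append a last symbol or delete a first symbol. A tour corresponds to a closed walk which, for each pair $(s,t)$ of the tour, descends from $s$ to $\overlap(s,t)$ and then ascends to $t$. Scanning $e_1,\dots,e_m$ amounts to scanning this graph from the top down.

For a tour $T$, let $A_i=A_i(T)\subseteq V$ be the set of ends covered by $T\cap\{e_1,\dots,e_i\}$, with $A_0=\emptyset$. The pair $e_i$ is \emph{active} if neither of its ends lies in $A_{i-1}$. All pairs of $T$ are active. An active pair outside $T$ is called \emph{blocking}. In other words, a blocking pair precedes both pairs of $T$ with which it shares an end.

If $(s,t)$ is active, then the descent from $s$ and the ascent to $t$ both pass through the vertex $\overlap(s,t)$. The proofs below are phrased in terms of pairs only.

\subsection{Normalizing a Solution}\label{sec:normal}
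Among the tours of maximum weight, let $T^*$ be the one whose characteristic vector, in the order $e_1,\dots,e_m$, is lexicographically largest.

Place the $n$ pairs of $T^*$ on a circle in the order of the tour. For each blocking pair $(s,t)$, draw a chord between the pair of $T^*$ containing the tail of $s$ and the pair of $T^*$ containing the head of $t$. Let $\Gamma$ be the graph formed by the circle and the chords.

\begin{lemma}\label{lem:planar}
No two chords cross. In particular, $\Gamma$ is outerplanar.
\end{lemma}
\begin{proof}
Consider the chord of a blocking pair $(s,t)$, with endpoints $(s,t')$ and $(s',t)$. To \emph{exchange} along it is to replace these two pairs by $(s,t)$ and $(s',t')$. This swaps the successors of $s$ and $s'$, so it splits the tour into two cycles, one on each side of the chord.

Suppose that two chords cross, so that they have four distinct, interleaving endpoints. After the exchange along the first chord, the endpoints of the second lie on different cycles. The exchange along the second chord therefore merges the two cycles. We obtain a tour $T'$ containing all four new pairs.

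By Lemma~\ref{lem:monge}, $T'$ is at least as heavy as $T^*$. Each of the four removed pairs is preceded by an added blocking pair. So the earliest pair on which the two tours differ belongs to $T'$. This contradicts the choice of $T^*$.
\end{proof}

\section{Fractional Greedy Algorithm}\label{sec:greedy}

Algorithm~\ref{alg:frac} computes a number $x_i\ge0$ for each pair $e_i$, and vectors $y^0,\dots,y^m\in\mathbb R^V$. It runs in polynomial time, since all numbers are dyadic rationals with $O(m)$ bits.

\begin{algorithm}[ht]
\caption{Fractional Greedy Algorithm}\label{alg:frac}
\begin{algorithmic}[1]
\State $y^0\gets 0$
\For{$i$ from $1$ to $m$}
\State let $a,b$ be the ends of $e_i$
\State $x_i\gets\max\{0,(1-y^{i-1}_a-y^{i-1}_b)/2\}$
\State obtain $y^i$ from $y^{i-1}$ by adding $x_i$ to the coordinates $a$ and $b$
\EndFor
\end{algorithmic}
\end{algorithm}

After step $i$ we have $y^i_a+y^i_b\ge1$, with equality whenever $x_i>0$. Consequently $y^i\in[0,1]^V$. Thus the numbers $x_j$ of all pairs containing a given end sum to at most $1$.

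We regard $y^i$ as a prediction of the indicator vector $\mathbf 1_{A_i}$. Define the \emph{error}
\[d_i(T)=\|y^i-\mathbf 1_{A_i(T)}\|_2^2\,.\]

\begin{lemma}\label{lem:error}
For every tour $T$ and every $i$,
\[\sum_{j\le i:\ e_j\text{ is active}}x_j\ \ge\ \sum_{j\le i}x_j^2+\frac{d_i(T)}2\,.\]
\end{lemma}
\begin{proof}
We follow the potential $\frac12\|y-\mathbf 1_A\|_2^2$, which is initially zero. In step $j$, with $e_j=\{a,b\}$, we first update $y$ and then update $A$.

If $x_j>0$, the update of $y$ changes the potential by
\[\sum_{v\in\{a,b\}}\Big(x_j\big(y^j_v-\mathbf 1_{A_{j-1}}(v)\big)-\frac{x_j^2}2\Big)
= x_j\big(1-|A_{j-1}\cap e_j|\big)-x_j^2\,.\]
This is $x_j-x_j^2$ if $e_j$ is active, and at most $-x_j^2$ otherwise. If $x_j=0$, there is no change.

The set $A$ changes only if $e_j\in T$. In that case both $a$ and $b$ enter $A$, and the potential changes by $1-y^j_a-y^j_b\le0$. Summing over $j\le i$ gives the claim.
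\end{proof}

For a constant $\delta>0$, call the instance \emph{$\delta$-predictable} if $d_i(T^*)\le\delta n$ for all $i$. The algorithms do not need to know whether this holds. We design one algorithm for each case and run both.

\section{Unpredictable Instances}\label{sec:far}

\begin{theorem}\label{thm:far}
For every rational constant $\delta>0$, there is a deterministic algorithm running in time $(2e^{-0.1975\,\delta})^n\,2^{o(n)}\poly(N)$ that outputs a tour or reports failure. If the instance is not $\delta$-predictable, it outputs a tour of maximum weight.
\end{theorem}

The algorithm tries all values of $i$. Throughout this section, fix $i$ and put
\[Q=\sum_{j\le i}x_j^2,\qquad \Sigma=\sum_{j\le i}x_j\,.\]
Let $H$ be the undirected multigraph on $\mathcal S$ with an edge $st$ of weight $x_j$ for every $e_j=(s,t)$ with $j\le i$. All weighted degrees in $H$ are at most $2$.

For $X\subseteq\mathcal S$, let $\cut(X)$ be the weight of the edges of $H$ leaving $X$, and let
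\[\bias(X)=\Sigma-2\cut(X)\,.\]
We show that sets of large bias are rare, and then that they suffice for building $T^*$.

\subsection{Biased Sets Are Rare}

\begin{lemma}\label{lem:rare}
For every real $B$, at most $2^ne^{-0.395B}$ sets $X\subseteq\mathcal S$ satisfy $\bias(X)\ge Q+B$.
\end{lemma}
\begin{proof}
Put $\lambda=0.395$ and $\rho=2\lambda=0.79$. Let $\Theta$ be $\lambda$ times the weighted adjacency matrix of $H$. It is symmetric and nonnegative, has zero diagonal, and has row sums at most $\rho$. Hence its spectral norm is at most $\rho$. Any two strings are joined by at most two edges of $H$, so $\tr\Theta^2\le4\lambda^2Q=\rho^2Q$.

Encode $X$ by a vector $z\in\{-1,1\}^{\mathcal S}$. Then $\lambda\bias(X)=\frac12z^\top\Theta z$. Let $z$ be uniformly random and let $g$ be a standard Gaussian vector. The power series of $\exp(\frac12z^\top\Theta z)$ has nonnegative coefficients, and the expectation of any monomial in $z$ is at most that of the same monomial in $g$. Therefore
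\[\mathbb E\,e^{\lambda\bias(X)}\le\mathbb E\,e^{\frac12g^\top\Theta g}=\det(I-\Theta)^{-1/2}\,.\]
Termwise integration is justified because $\Theta$ is nonnegative and has norm less than $1$.

Using $\tr\Theta=0$ and $\tr\Theta^k\le\rho^{k-2}\tr\Theta^2$ for $k\ge2$, we get
\[\ln\det(I-\Theta)^{-1/2}=\frac12\sum_{k\ge2}\frac{\tr\Theta^k}k\le\frac Q2\big(-\ln(1-\rho)-\rho\big)\le\lambda Q\,.\]
The last step holds because $-\ln0.21-0.79<0.771<\rho$. Markov's inequality completes the proof.
\end{proof}

\subsection{Building the Tour Through Biased Sets}
We need an ordering lemma, which will be used again in Section~\ref{sec:det}.

\begin{lemma}\label{lem:order}
Consider a loopless multigraph with nonnegative edge weights, total weight $M$, and weighted degrees at most $\Delta$. Its vertices can be ordered so that the edges leaving any prefix have total weight at most $M/2+\Delta$.
\end{lemma}
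\begin{proof}
Put the vertices of degree zero first and ignore them. For the current prefix $P$, let $p$ be the sum of its degrees and let $c(P)$ be the weight leaving it. By averaging, some vertex $v\notin P$, of degree $d$, sends weight at least $d\cdot c(P)/(2M-p)$ to $P$. Append $v$. Then
\begin{equation}\label{eq:step}
c(P\cup\{v\})\le c(P)\Big(1-\frac{2d}{2M-p}\Big)+d\,.
\end{equation}
If $2d>2M-p$, the degrees of the vertices still unplaced sum to less than $d\le\Delta$. Then this cut and all later ones are below $\Delta$.

Until that happens, we claim that
\[c(P)\le f(p)+\sum_{u\in P}\frac{\deg(u)^2}{2M},\qquad\text{where } f(p)=\frac{p(2M-p)}{2M}\,.\]
This follows by induction from~\eqref{eq:step}, since the factor in parentheses lies in $[0,1]$ and
\[f(p)\Big(1-\frac{2d}{2M-p}\Big)+d=f(p+d)+\frac{d^2}{2M}\,.\]
Finally, $f(p)\le M/2$, and the sum over $u\in P$ is at most $\Delta$.
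\end{proof}

We also use the following consequence of the planar separator theorem~\cite{LT80}. For every $r\ge1$, an $n$-vertex planar graph has a set of $O(n/\sqrt r)$ vertices whose removal leaves components with at most $r$ vertices each.

\begin{lemma}\label{lem:segments}
There is an absolute constant $c$ with the following property. The tour $T^*$ can be cut into at most $cn^{3/4}$ segments, and the segments can be listed one after another, so that every prefix $X$ of the resulting list of strings satisfies
\[\bias(X)\ge Q+d_i(T^*)/2-cn^{3/4}\,.\]
\end{lemma}
\begin{proof}
Let $r=\lceil\sqrt n\,\rceil$. By Lemma~\ref{lem:planar}, there is a nonempty set $Z$ of $O(n^{3/4})$ pairs of $T^*$ such that every component of $\Gamma-Z$ has at most $r$ vertices. Removing $Z$ cuts $T^*$ into $|Z|$ segments.

Join two strings if they form an active pair that shares no end with a pair of $Z$. Call the components of this graph \emph{regions}. Each segment lies in one region.

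Each region has at most $2r$ strings. To see this, take a string having an end in some pair of $T^*\setminus Z$, and assign it to the component of $\Gamma-Z$ containing that pair. This is well defined, since the two pairs of $T^*$ at a string are adjacent in $\Gamma$. Joined strings are assigned to the same component, each component receives at most $2r$ strings, and unassigned strings are isolated.

Let $C$ be the sum of $x_j$ over the active pairs $e_j$ with $j\le i$. An active pair joining different regions contains one of the $2|Z|$ ends of $Z$. The values $x_j$ of such pairs therefore sum to at most $2|Z|$.

Contract the regions in $H$ and delete loops. The resulting multigraph has total weight $M\le\Sigma-C+2|Z|$ and degrees at most $4r$. Order the regions by Lemma~\ref{lem:order}. Within each region list the segments in any order, with each segment written in the order of the tour.

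A prefix $X$ of this list consists of a prefix of the regions and at most $2r$ further strings. Hence $\cut(X)\le M/2+8r$, and
\[\bias(X)\ge\Sigma-M-16r\ge C-2|Z|-16r\,.\]
By Lemma~\ref{lem:error}, $C\ge Q+d_i(T^*)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:far}]
Let $\mathcal X$ be the family of sets $X$ with $\bias(X)\ge Q+\delta n/2-cn^{3/4}$. Membership in $\mathcal X$ can be tested in polynomial time. By Lemma~\ref{lem:rare},
\[|\mathcal X|\le(2e^{-0.1975\,\delta})^n\,2^{o(n)}\,.\]

Guess the number $q\le cn^{3/4}$ of segments, the first and last string of each segment in the order of the list, and the cyclic order in which the segments are joined. There are $2^{O(n^{3/4}\log n)}=2^{o(n)}$ guesses.

For each guess, build the segments one after another by dynamic programming. A state consists of the set $X$ of strings used, the number of the current segment, and the last string used. It stores the best weight achievable. A transition appends an unused string, either to the current segment or, when that segment has reached its prescribed last string, as the prescribed first string of the next one. We create only states that are reachable through sets in $\mathcal X$. This takes time $|\mathcal X|\poly(N)$.

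Any $q$ segments that have the guessed endpoints and partition $\mathcal S$ close up into a tour. The weight of the joining pairs is fixed by the guess. We output the heaviest tour found over all $i$ and all guesses. If $d_i(T^*)>\delta n$ for some $i$, then by Lemma~\ref{lem:segments} the tour $T^*$ is among the candidates.
\end{proof}

\section{Predictable Instances}\label{sec:near}

\subsection{Sweeping Through the Pairs}
For $A\subseteq V$, let $h(A)$ be the number of strings with exactly one end in $A$.

Let $f_1,\dots,f_m$ be any ordering of the pairs. Let $\mathcal A_0,\dots,\mathcal A_m$ be families of subsets of $V$ with polynomial-time membership tests. A tour is \emph{admissible} if, for each $i$, the set of ends covered by its pairs among $f_1,\dots,f_i$ belongs to $\mathcal A_i$. Put
\[K_\gamma=\sum_{i=0}^m\ \sum_{A\in\mathcal A_i}2^{\gamma h(A)}\,.\]

\begin{lemma}\label{lem:sweep}
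If an admissible tour exists, a heaviest one can be found
\begin{enumerate}
\item[(a)] in time $K_{1/2}\poly(N)$ with probability at least $2/3$;
\item[(b)] deterministically in time $K_{1.19}\poly(N)$.
\end{enumerate}
\end{lemma}

This is an adaptation of the path decomposition algorithms of~\cite{CKN18,BCKN15}. We give the details because our states are restricted to the families $\mathcal A_i$.

For perfect matchings $P,R$ on the same set, let $\langle P,R\rangle$ be $1$ if their union is a single cycle, and $0$ otherwise. Two copies of one edge count as a cycle. Split an ordered set $U=\{u_0,\dots,u_{h-1}\}$ of even size into groups
\[u_0\mid u_1,u_2\mid u_3,u_4\mid\dots\mid u_{h-3},u_{h-2}\mid u_{h-1}\,.\]
A \emph{basis matching} is a perfect matching on $U$ in which every edge joins two adjacent groups. It has exactly one edge between each two adjacent groups. There are $2^{h/2-1}$ basis matchings.

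\begin{proposition}[{\cite[Proposition~3.2 and Theorem~3.4 of the arXiv version]{CKN18}}]\label{prop:ckn}
The basis matchings can be indexed as $B_a$, $a\in\{0,1\}^{h/2-1}$, so that all perfect matchings $P,R$ on $U$ satisfy
\[\langle P,R\rangle\equiv\sum_a\langle P,B_a\rangle\langle R,B_{\bar a}\rangle\pmod2\,,\]
where $\bar a$ is the complement of $a$.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
The table entry $(i,A)$, for $A\in\mathcal A_i$, describes the \emph{partial solutions} covering exactly $A$. These are the subsets of $\{f_1,\dots,f_i\}$ in which no two pairs share an end, which respect $\mathcal A_0,\dots,\mathcal A_i$, and which contain no cycle unless they are tours. The entry is computed from $(i-1,A)$ and, if $f_i\subseteq A$, from $(i-1,A\setminus f_i)$. Only reachable entries are created.

For $A\notin\{\emptyset,V\}$, a partial solution consists of paths. Its \emph{pattern} matches the two unused ends of each path that contains at least one pair. This is a perfect matching on a set of $h(A)$ ends that depends only on $A$.

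To add a pair $\{a,b\}$, we first \emph{insert} the two ends of each previously untouched string of the pair, matched to each other. We then \emph{glue} $a$ and $b$, which means deleting them and matching their partners. If $a$ and $b$ were matched to each other, the partial solution is discarded, unless it has just become a tour. The first pair of a partial solution, and any step that closes its only path, involve patterns on two points and are handled directly. In all other cases we have
\begin{equation}\label{eq:adjoint}
\langle\glue(P),R\rangle=\langle P,R+ab\rangle,\qquad
\langle P+ab,R\rangle=\langle P,\glue(R)\rangle\,,
\end{equation}
where a discarded matching contributes $0$.

\medskip\noindent\emph{Part (a).}
Let $\mathbb F$ be a field of characteristic $2$ and polynomial size at least $3n(m+1)$. Choose $r_e\in\mathbb F$ independently at random for each pair $e$. Give each partial solution the coefficient $\prod_e r_ez^{w(e)}\in\mathbb F[z]$, the product being over its pairs. The degree in $z$ is $O(N)$.

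Call two linear combinations of perfect matchings \emph{equivalent} if they have the same value of $\langle\cdot,R\rangle$ for every $R$. By~\eqref{eq:adjoint}, inserting and gluing preserve equivalence. In each entry we store a combination of basis matchings that is equivalent to the sum of the patterns of its partial solutions, with their coefficients.

Appending two new points matched to each other sends basis matchings to basis matchings. So does gluing the last two points, apart from discarded terms. It remains to show how to reorder the points, and it is enough to swap two neighbors.

A swap inside a group preserves the set of basis matchings. For a swap between adjacent groups, take a basis matching and consider its at most three edges that touch these groups. They form a perfect matching on at most six points. By Proposition~\ref{prop:ckn}, it is equivalent to a sum of at most four basis matchings on these points in their new order. Restoring the other edges preserves equivalence by~\eqref{eq:adjoint}, and gives basis matchings for the new order of all the points. Thus each entry is computed in time $2^{h(A)/2}\poly(N)$.

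The final entry is $\sum_T z^{w(T)}\prod_{e\in T}r_e$, summed over the admissible tours. Distinct tours give distinct monomials in the $r_e$. By the Schwartz--Zippel lemma, the degree in $z$ equals the maximum weight of an admissible tour, except with probability at most $n/|\mathbb F|$.

To recover a tour, try forbidding the pairs one at a time, and keep a pair forbidden whenever the maximum weight does not drop. With fresh random choices, all $m+1$ computations are correct with probability at least $2/3$.

\medskip\noindent\emph{Part (b).}
In each entry we store a list of partial solutions that preserves, for every $R$, the largest weight of a partial solution whose pattern $P$ has $\langle P,R\rangle=1$. By~\eqref{eq:adjoint}, this property survives the transitions.

To shorten a list, associate with each pattern $P$ the vector $(\langle P,B_a\rangle)_a$ over $\mathrm{GF}(2)$, and keep a maximum-weight basis of these vectors. The vector of a dropped solution is a sum of vectors of kept solutions that are at least as heavy. By Proposition~\ref{prop:ckn}, the property is preserved.

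The values of $h$ in an entry and in its two predecessors differ by at most $2$. Hence the list has length $O(2^{h(A)/2})$ before it is shortened. As in~\cite{BCKN15}, a maximum-weight basis is found in time $2^{\omega h(A)/2}\poly(N)$, where $\omega<2.38$ is the exponent of matrix multiplication.
\end{proof}

\subsection{Randomized Algorithm}

\begin{theorem}\label{thm:rand}
If the instance is $0.08$-predictable, a tour of maximum weight can be found in time $1.96^n\poly(N)$ with probability at least $2/3$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:sweep}(a) to the ordering $e_1,\dots,e_m$ and the families
\[\mathcal A_i=\{A\subseteq V:\|y^i-\mathbf 1_A\|_2^2\le0.08n\}\,.\]
The tour $T^*$ is admissible. For each $i$,
\[\sum_{A\in\mathcal A_i}2^{h(A)/2}\le e^{0.24n}\sum_{A\subseteq V}2^{h(A)/2}e^{-3\|y^i-\mathbf 1_A\|_2^2}\,.\]
The last sum is a product over the strings. A string whose ends have values $p,q$ in $y^i$ contributes the factor
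\[\varphi(p,q)=\sum_{a,b\in\{0,1\}}2^{|a-b|/2}e^{-3(a-p)^2-3(b-q)^2}\,.\]
Lemma~\ref{lem:numeric} in the appendix shows that $\varphi(p,q)<1.54$. Since $1.54\,e^{0.24}<1.96$, the theorem follows.
\end{proof}

\subsection{Deterministic Algorithm}\label{sec:det}
The value $h(A)$ can be as large as $n$, so Lemma~\ref{lem:sweep}(b) is too slow for the ordering $e_1,\dots,e_m$. We avoid this by sweeping through blocks of pairs in a different order.

\begin{theorem}\label{thm:det}
If the instance is $0.0003$-predictable, a tour of maximum weight can be found deterministically in time $1.98^n\poly(N)$.
\end{theorem}
\begin{proof}
Write $A_i=A_i(T^*)$ and $W_i=\{v\in V:y^i_v\ge1/2\}$. Each end in $A_i\triangle W_i$ contributes at least $1/4$ to $d_i(T^*)$. Hence $|A_i\triangle W_i|\le0.0012n$.

Choose $0=i_0\le i_1\le\dots\le i_{16}=m$ so that each block $e_{i_{k-1}+1},\dots,e_{i_k}$ contains at most $\lceil n/16\rceil$ pairs of $T^*$. Form a multigraph on the $16$ blocks. For each string, add an edge between the blocks containing its two pairs of $T^*$, omitting loops. There are at most $n$ edges, and the degrees are at most $\Delta=n/8+2$.

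Order the blocks by Lemma~\ref{lem:order}, and keep the original order inside each block. The algorithm tries all choices of the $i_k$ and all orders of the blocks, which is polynomially many possibilities.

Let $A$ be the set of ends covered by $T^*$ at some moment of this sweep. Between blocks, $h(A)\le n/2+\Delta$. A block adds at most $\Delta$ ends, so inside a block $A$ differs by at most $\Delta/2$ ends from its value at one of the two boundaries. Thus, at all times,
\begin{equation}\label{eq:h}
h(A)\le n/2+3\Delta/2=11n/16+3\,.
\end{equation}

The set $A$ is a disjoint union of some sets $A_{i_k}\setminus A_{i_{k-1}}$ and at most one set $A_i\setminus A_{i_{k-1}}$ coming from the current block. So it is a symmetric difference of at most $17$ sets $A_j$, whose indices the algorithm knows. Let $W$ be the symmetric difference of the corresponding sets $W_j$. Then
\begin{equation}\label{eq:ball}
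|A\triangle W|\le17\cdot0.0012n=0.0102\cdot2n\,.
\end{equation}

For each moment of the sweep, take the family of all sets satisfying~\eqref{eq:h} and~\eqref{eq:ball}. For the correct guess, $T^*$ is admissible. Each family has at most $2^{2nH_2(0.0102)}\le2^{0.165n}$ members, where $H_2$ is the binary entropy function. Therefore
\[K_{1.19}\le2^{(0.165+1.19\cdot11/16)n}\poly(n)\le2^{0.984n}\poly(n)\,.\]
Since $2^{0.984}<1.98$, Lemma~\ref{lem:sweep}(b) gives the result.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time bounds of Theorems~\ref{thm:far}, \ref{thm:rand}, and~\ref{thm:det} hold on all instances. Only the optimality of the output depends on predictability.

For part~(a), run the algorithm of Theorem~\ref{thm:far} with $\delta=0.08$ and the algorithm of Theorem~\ref{thm:rand}. Return the heavier of the valid tours they find. One of the two theorems applies, so this tour has maximum weight with probability at least $2/3$. The time bound follows from $2e^{-0.1975\cdot0.08}<1.969$.

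For part~(b), do the same with $\delta=0.0003$ and Theorem~\ref{thm:det}. Here $2e^{-0.1975\cdot0.0003}<1.99989$.

In both cases, the strict inequality absorbs the factor $2^{o(n)}$. The added one-symbol string changes the running time only by a constant factor.
\end{proof}

\section{Further Directions and Open Problems}

\begin{description}
\item[Monge sequences.] Strings entered the proofs only through Lemma~\ref{lem:monge} and the polynomial bound on the weights. Theorem~\ref{thm:main} therefore holds for any asymmetric TSP instance with polynomially bounded nonnegative integer weights and a given ordering of the pairs that satisfies Lemma~\ref{lem:monge}. Such orderings are the Monge sequences of Hoffman~\cite{Hof63}. Part~(b) only adds and compares weights, so it allows weights of any size.

\item[Polynomial space.] Both algorithms use exponential space. Can the structure of Section~\ref{sec:normal} be used to solve SCS in time $(2-\varepsilon)^n\poly(N)$ and polynomial space?

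\item[Approximation.] Lemma~\ref{lem:error} holds for every tour and concerns quantities computed in polynomial time. Can it be combined with Lemma~\ref{lem:planar} to obtain better approximation algorithms?
\end{description}

\appendix
\section{A Numerical Bound}

\begin{lemma}\label{lem:numeric}
For all real $p,q$, the function $\varphi$ from the proof of Theorem~\ref{thm:rand} satisfies $\varphi(p,q)<1.54$.
\end{lemma}
\begin{proof}
Put $\alpha=p+q-1$, $\beta=p-q$, and $s=\sqrt{\alpha^2+\beta^2}$. Expanding the four terms gives
\[\varphi(p,q)=e^{-1.5(1+s^2)}\big(2\cosh3\alpha+2\sqrt2\cosh3\beta\big)\,.\]
The power series of $\cosh$ shows that $(\cosh3\alpha-1)+(\cosh3\beta-1)\le\cosh3s-1$. Hence $\varphi(p,q)\le\psi(s)$, where
\begin{align*}
\psi(s)&=e^{-1.5(1+s^2)}\big(2+2\sqrt2\cosh3s\big)\\
&=2e^{-1.5(1+s^2)}+\sqrt2\,e^{-1.5(1+s)^2}+\sqrt2\,e^{-1.5(1-s)^2}\,.
\end{align*}

The derivative $\psi'(s)$ has the sign of $g(s)-s$, where
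\[g(s)=\frac{\sqrt2\sinh3s}{1+\sqrt2\cosh3s}\,.\]
With $c=\cosh3s$, we have $g'(s)=3\sqrt2(c+\sqrt2)/(1+\sqrt2c)^2$, which decreases in $c$. So $g$ is concave on $[0,\infty)$. Moreover, $g(0)=0$, $g(0.9)>0.905$, and $g(0.92)<0.911$. It follows that $\psi$ attains its maximum over $[0,\infty)$ in the interval $[0.9,0.92]$.

On this interval the first two terms of $\psi$ decrease and the third increases. Evaluating the first two at $0.9$ and the third at $0.92$ gives
\[\psi(s)\le0.1325+0.0063+1.4008<1.54\,.\qedhere\]
\end{proof}

\end{document}
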